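\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb C}
\newcommand{\BE}{\mathbb E}
\newcommand{\BF}{\mathbb F}
\newcommand{\ur}{\underline{\mathbf R}}
\newcommand{\Mn}{M_{\langle n\rangle}}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\ww}{\mathbf w}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\ot}{\otimes}
\newcommand{\hA}{\widehat A}
\DeclareMathOperator{\tr}{tr}
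\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ex}{\mathbf E}

\begin{document}

\title[Koszul cycles and the border rank of matrix multiplication]{Products of Koszul cycles and the border rank of matrix multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the border rank of the $n\times n$ matrix multiplication tensor over $\BC$ is at least $(1+2/\sqrt3-o(1))n^2$, where $1+2/\sqrt3=2.1547\ldots$. For rectangular matrices of any fixed shape we likewise exceed the leading coefficient that Koszul flattenings can reach. The proof attaches two spaces of Koszul cycles to a border rank algorithm and shows that their product is too large for the space that must contain it. The limit is controlled by a normal form, which we obtain from H\"ormander's $L^2$ estimate.
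\end{abstract}

\keywords{matrix multiplication complexity, border rank, Koszul flattening, H\"ormander's estimate}
\maketitle

\section{Introduction}

Strassen's algorithm \cite{Str69} multiplies two $n\times n$ matrices with far fewer than $n^3$ operations. By a theorem of Bini \cite{Bini}, the optimal exponent is determined by the growth of the \emph{border rank} $\ur(\Mn)$, the least $r$ for which the matrix multiplication tensor $\Mn$ is a limit of sums of $r$ tensors of rank one.

Lower bounds for this number have come slowly. Strassen \cite{Str83} proved $\ur(\Mn)\ge \frac32n^2$, and Lickteig \cite{Lick} added a linear term. Landsberg and Ottaviani \cite{LO} reached $2n^2-n$ with Koszul flattenings. Landsberg and Micha{\l}ek combined these with border substitution to obtain $2n^2-n+1$ in \cite{LM17} and $2n^2-\lceil\log_2n\rceil-1$ in \cite{LM18}, the best published bound for large $n$. Border apolarity \cite{CHL} and nonlinear flattenings \cite{DM} have since been applied to small or very unbalanced formats. Lovitz \cite{Lov} showed that no linear flattening can certify more than $2n^2-1$.

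In this article we prove
\[
\ur(\Mn)\ \ge\ \Bigl(1+\frac{2}{\sqrt3}-o(1)\Bigr)n^2 .
\]

The idea is as follows. Given a decomposition with $r$ terms and $q$ auxiliary matrices, each term defines a differential on the exterior algebra of $\BC^q$. The cycles for these differentials form two spaces of matrix-valued forms, which are large when $r$ is small. A Koszul flattening bounds their dimensions from above. We multiply them instead. A product of cycles is a cycle, so the product of the two spaces lies in a third space, which is small when $r$ is small. This is an exterior algebra analog of the compressibility that underlies the substitution method, see \cite{LM18}.

Two further steps turn this observation into a bound on border rank. We let the auxiliary matrices move with the algorithm, so that the third space stays evenly spread over the exterior algebra in the limit. We then vary two of the matrices. A matrix has $n^2$ entries, while a column of a cycle has only $O(n)$, and this leaves room to enlarge the two spaces of cycles almost independently.

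\subsection*{Overview}
The three spaces are defined in \S\ref{cyclesect}. The lemma that spreads out the third one is proved in \S\ref{balsect}, and \S\ref{normsect} derives the normal form from it. The spaces of cycles are enlarged in \S\ref{varsect}. The lower bounds are Theorem \ref{rectthm} for rectangular matrices and Theorem \ref{mainthm} for square ones, both in \S\ref{boundsect}.

\subsection*{Notation}
Vector spaces are complex, and $U,V,W$ are coordinate spaces of dimensions $\uu,\vv,\ww$. We put $A^*=\Hom(V,U)$, $B^*=\Hom(W,V)$ and $C^*=\Hom(U,W)$. The tensor $M=M_{\langle\uu,\vv,\ww\rangle}\in A\ot B\ot C$ is $M(\alpha,y,z)=\tr(\alpha yz)$, so that $M(\cdot,y,z)=yz\in A=V\ot U^*$. We take $(\uu,\vv,\ww)=(un,vn,wn)$ with $u,v,w$ positive integers. The symbols $O(\cdot)$ and $o(1)$ refer to $n\to\infty$ with $u,v,w$ and $q$ fixed.

We write $[q]=\{1,\dots,q\}$ and $\Lambda^p=\Lambda^p\BC^q$. Contraction with the $l$-th coordinate is $\iota_l$. We set $\Lambda^p_k=\Lambda^p\cap\ker\iota_k$ and $\Lambda^p_{kl}=\Lambda^p_k\cap\Lambda^p_l$.

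Standard bases are orthonormal, $\dagger$ denotes the adjoint, and $P_X$ is the orthogonal projection onto $X$. The operator norm is $\|\cdot\|$, the Hilbert--Schmidt norm is $\|\cdot\|_2$, and $\tr_{Z}$ is the partial trace over a tensor factor $Z$. A subspace is \emph{defined over} a subfield of $\BC$ if it has a basis with coordinates in that subfield.

\section{Koszul cycles}\label{cyclesect}

Fix integers $p,p'\ge2$ and $q$ with $d:=p+p'<q$. We will want the first factors of a decomposition to be linearly independent, so we enlarge $A$ to $\hA=A\oplus\BC^r$. Elements of $A^*$ are extended by zero on $\BC^r$. Consider
\[
T=\sum_{i=1}^r a_i\ot b_i\ot c_i\in\hA\ot B\ot C
\qquad\text{and}\qquad \alpha_1,\dots,\alpha_q\in A^* .
\]
The $i$-th term defines the antiderivation $\delta_i=\sum_{l}\alpha_l(a_i)\,\iota_l$ of the exterior algebra.

\begin{definition}
The \emph{cycle spaces} of these data are
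\begin{align*}
K&=\{y\in B^*\ot\Lambda^p\mid \delta_i\,y(b_i)=0\text{ for all }i\},\\
L&=\{z\in C^*\ot\Lambda^{p'}\mid \delta_i\,z(c_i)=0\text{ for all }i\},\\
H&=\textstyle\sum_i a_i\ot(\Lambda^d\cap\ker\delta_i)\subset \hA\ot\Lambda^d .
\end{align*}
For distinct $k,l\in[q]$, the spaces $K_k$, $L_k$ and $H_{kl}$ are defined in the same way, with $\Lambda^{p-1}_k$, $\Lambda^{p'-1}_k$ and $\Lambda^{d-2}_{kl}$ in place of $\Lambda^p$, $\Lambda^{p'}$ and $\Lambda^d$.
\end{definition}

Note that $K_k$, $L_k$ and $H_{kl}=H_{lk}$ do not depend on $\alpha_k$. For $y\in B^*\ot\Lambda^p$ and $z\in C^*\ot\Lambda^{p'}$ put $T(\cdot,y\wedge z)=\sum_i a_i\ot y(b_i)\wedge z(c_i)$. When $T=M$ this is the product of two matrices of forms, and we denote it by $y\wedge z$.

\begin{lemma}\label{rellem}
For $y\in K$ and $z\in L$,
\[
T(\cdot,y\wedge z)\in H,\qquad \sum_lT(\alpha_l,\iota_ly,\cdot)=0,\qquad \sum_lT(\alpha_l,\cdot,\iota_lz)=0 .
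\]
Moreover $\iota_kK\subset K_k$, $\iota_kL\subset L_k$ and $\iota_k\iota_lH\subset H_{kl}$.
\end{lemma}

\begin{proof}
The first assertion holds because $\ker\delta_i$ is a subalgebra. The two sums equal $\sum_i c_i\ot\delta_iy(b_i)$ and $\sum_i b_i\ot\delta_iz(c_i)$. The inclusions hold because contractions anticommute.
\end{proof}

The two sums are Koszul flattenings of $T$ in the sense of \cite{LO}.

\begin{lemma}\label{dimlem}
Assume that
\begin{equation}\label{range}
q\le\uu\vv,\qquad (p-1)\Bigl\lceil\frac r{q-1}\Bigr\rceil\le\vv\ww,\qquad (p'-1)\Bigl\lceil\frac r{q-1}\Bigr\rceil\le\uu\ww .
\end{equation}
Then there is a nonempty Zariski open set of data $(a_i,b_i,c_i,\alpha_l)$, defined over $\mathbb Q$, on which, for all $k\neq l$,
\begin{equation}\label{dims}
\begin{gathered}
\dim K\ge\binom qp\Bigl(\vv\ww-r\frac pq\Bigr),\qquad
\dim K_k\le\binom{q-1}{p-1}\Bigl(\vv\ww-r\frac{p-1}{q-1}\Bigr),\\
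\dim L\ge\binom q{p'}\Bigl(\uu\ww-r\frac {p'}q\Bigr),\qquad
\dim L_k\le\binom{q-1}{p'-1}\Bigl(\uu\ww-r\frac{p'-1}{q-1}\Bigr),\\
\dim H_{kl}\le r\,\frac{q-d}{q-2}\binom{q-2}{d-2}.
\end{gathered}
\end{equation}
\end{lemma}

We call the data in this open set \emph{regular}.

\begin{proof}
Contraction with a nonzero linear form is an exact differential. On $\Lambda^p$ it has rank $\binom{q-1}{p-1}$ and kernel of dimension $\binom{q-1}{p}$. This gives the bounds for $K$ and $L$. Applied to $\BC^{q-2}$, it gives the bound for $H_{kl}$ whenever all the numbers $\alpha_m(a_i)$ are nonzero.

The bound for $K_k$ says that a matrix of integer polynomials has at least a given rank, so one example suffices. Take the $\alpha_l$ linearly independent. Choose the $a_i$ so that $\delta_i=\iota_{l(i)}$, where $l(i)\ne k$ and each value is taken at most $\lceil r/(q-1)\rceil$ times. Let the $b_i$ be general. Write $y=\sum_I y_I\ot e_I$ in the standard basis of $\Lambda^{p-1}_k$. The equations of $K_k$ are $y_I(b_i)=0$ for $l(i)\in I$. There are $r\binom{q-2}{p-2}$ of them, and they are independent by \eqref{range}. The space $L_k$ is treated in the same way.
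\end{proof}

\section{The balancing lemma}\label{balsect}

As $T$ tends to $M$, the space $H$ may concentrate over a small subspace of $\Lambda^d$. This happens, for instance, if all the $\delta_i$ become proportional fast enough. In this section we show that a suitable choice of the $\alpha_l$ always prevents it.

\subsection{A variance inequality}
Write $\partial_\zeta$ and $\bar\partial_\zeta$ for the holomorphic and antiholomorphic derivatives in the direction $\zeta$. We use H\"ormander's estimate \cite{Hor} in the following form, see \cite[Ch.~VIII, Thm.~6.1]{Dem}.

\begin{theorem}\label{horthm}
Let $\varphi$ be smooth and strictly plurisubharmonic on $\BC^m$, let $\chi$ be smooth, and let $\Gamma\ge0$ be continuous with $\int\Gamma e^{-\varphi}<\infty$. Suppose that $|\bar\partial_\zeta\chi|^2\le\Gamma\,\partial_\zeta\bar\partial_\zeta\varphi$ at every point and for every $\zeta\in\BC^m$. Then there is an entire function $\chi_0$ with
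$\int|\chi-\chi_0|^2e^{-\varphi}\le\int\Gamma e^{-\varphi}$.
\end{theorem}

The next consequence is known from work on complex versions of Pr\'ekopa's theorem \cite{Ber,CE}.

\begin{corollary}\label{varcor}
Suppose in addition that $\varphi$ and $\chi$ are invariant under multiplication of the variable by complex numbers of modulus one, and that $e^{-\varphi}$ is integrable. Then $\Var\chi\le\Ex\Gamma$ for the probability measure with density proportional to $e^{-\varphi}$.
\end{corollary}

\begin{proof}
Averaging over the circle does not increase the weighted $L^2$ norm, and it turns $\chi-\chi_0$ into $\chi-\chi_0(0)$.
\end{proof}

\subsection{Balancing}

\begin{lemma}[Balancing lemma]\label{ballem}
Given $d<q$ and $\epsilon>0$, there are integers $N\ge q$ and $r_0\geq N$ with the following property. Let $r\ge r_0$, let $a_1,\dots,a_r\in\hA$ be linearly independent, and let $\xi_1,\dots,\xi_r\in\BC^N$ be such that any $N$ of them are linearly independent. For a $q\times N$ matrix $g$, let $H(g)$ be the space $H$ formed with $\delta_i=\sum_l(g\xi_i)_l\,\iota_l$. Then for all $g$ in some nonempty open set,
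\begin{equation}\label{baleq}
\|gg^\dagger-N\Id\|<\frac N2
\qquad\text{and}\qquad
\Bigl\|\tr_{\hA}P_{H(g)}-r\,\frac{q-d}{q}\Id\Bigr\|<\epsilon r .
\end{equation}
\end{lemma}

The point is that $N$ and $r_0$ do not depend on how close the $a_i$ and $\xi_i$ are to a degenerate position.

\begin{proof}
We will choose a large $\lambda$ in terms of $q$ and $\epsilon$, then $N$, and then $r_0$. For $\sigma>0$ define
\[
\Phi=\Phi(g):\BC^r\ot\Lambda^{d+1}\to\hA\ot\Lambda^d,\qquad e_i\ot\omega\mapsto\sigma\,a_i\ot\delta_i\omega .
\]
This map is linear in $g$. Its rank is $\binom{q-1}d$ times the number of $i$ with $g\xi_i\ne0$, so it is at most $R:=r\binom{q-1}d$. If no $g\xi_i$ vanishes, its image is $H(g)$. Put
\[
G=(\Id+\Phi\Phi^\dagger)^{-1},\quad G'=(\Id+\Phi^\dagger\Phi)^{-1},\quad h=\Id-G=\Phi G'\Phi^\dagger,\quad \psi=\log\det(\Id+\Phi\Phi^\dagger).
\]
Then $0\le\tr h\le R$ and $\psi\ge 0$. On the compact set $\mathcal B=\{\|gg^\dagger-N\Id\|\le N/2\}$ fewer than $N$ of the $g\xi_i$ vanish, so $\Phi$ has rank at least $R-2^qN$ there. By compactness we may fix $\sigma$ so large that
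\begin{equation}\label{trh}
\tr h\ge R-2^{q+1}N\qquad\text{on }\mathcal B .
\end{equation}

Using $\Phi^\dagger G=G'\Phi^\dagger$ and $\Id-\Phi^\dagger G\Phi=G'$, we compute
\[
\partial_\zeta\bar\partial_\zeta\psi=\|G^{1/2}\Phi(\zeta)G'^{1/2}\|_2^2,
\qquad
\partial_\zeta h=G\,\Phi(\zeta)\,G'\Phi^\dagger .
\]
In particular $\psi$ is plurisubharmonic. Let $S$ be a Hermitian operator on $\Lambda^d$ with $\|S\|\le1$. Since $\|G\|\le1$ and $\|G'^{1/2}\Phi^\dagger\|_2^2=\tr h\le R$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{grad}
\bigl|\partial_\zeta\tr\bigl(h(\Id\ot S)\bigr)\bigr|^2\le R\,\partial_\zeta\bar\partial_\zeta\psi .
\end{equation}

Now draw $g$ at random with density proportional to $e^{-\varphi}$, where
\[
\varphi=\|g\|_2^2+\frac\lambda R\,\psi .
\]
Multiplying $g$ on the left by a unitary matrix conjugates all the $\delta_i$ by one and the same unitary automorphism of the exterior algebra. So the measure is $\mathrm U(q)$-invariant, and by Schur's lemma
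\[
\Ex\tr_{\hA}h=c\Id,\qquad \Ex gg^\dagger=N'\Id
\]
for some scalars $c,N'$. Differentiating the identity $\int e^{-\varphi(sg)}dg=s^{-2qN}\int e^{-\varphi(g)}dg$ at $s=1$ gives $\Ex(\|g\|_2^2+\frac\lambda R\tr h)=qN$. Hence $N-\lambda\le N'\le N$.

By \eqref{grad}, Corollary \ref{varcor} applies to the real function $\tr(h(\Id\ot S))$ with $\Gamma=R^2/\lambda$. For a Hermitian $q\times q$ matrix $S$ with $\|S\|\le1$, it applies to $\tr(gg^\dagger S)$ with $\Gamma=\|g\|_2^2$. Summing over orthonormal bases of Hermitian matrices, we get
\[
\Ex\|\tr_{\hA}h-c\Id\|_2^2\le\frac{16^qr^2}{\lambda},\qquad \Ex\|gg^\dagger-N'\Id\|_2^2\le q^3N .
\]
Take $\lambda$ large, and then $N$ large. By Markov's inequality, the open set on which
\[
\|\tr_{\hA}h-c\Id\|<\epsilon r/4,\qquad \|gg^\dagger-N\Id\|<N/2,\qquad g\xi_i\neq0\ \text{ for all } i
\]
has positive measure. On this set $P_{H(g)}-h$ is positive semidefinite. By \eqref{trh} its trace is at most $2^{q+1}N$, which is at most $\epsilon r/4$ if $r_0$ is large. So all eigenvalues of $\tr_{\hA}P_{H(g)}$ are at distance less than $\epsilon r/2$ from $c$. Their mean is $R/\binom qd=r(q-d)/q$, and \eqref{baleq} follows.
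\end{proof}

\section{A normal form for the limiting cycle spaces}\label{normsect}

Let $N$ and $r_0$ be given by Lemma \ref{ballem} for $\epsilon=1/q$. They do not depend on $n$. We now pass to the limit along a border rank algorithm. The matrices supplied by the balancing lemma are special, but only in a bounded number of parameters. This is recorded in part (5) below.

\begin{proposition}\label{normprop}
Suppose that $\ur(M)\le r$, that \eqref{range} holds, and that $r\ge r_0$ and $\uu\vv\ge N$. Then there exist matrices $\alpha_1,\dots,\alpha_q\in A^*$, subspaces $K,L,H,K_k,L_k$ and $H_{kl}=H_{lk}$ of the same ambient spaces as in \S\ref{cyclesect}, and countable subfields $\BF_1,\dots,\BF_q\subset\BC$ such that:
\begin{enumerate}
\item for $y\in K$ and $z\in L$ we have $y\wedge z\in H$, $\sum_l\alpha_l(\iota_ly)=0$ and $\sum_l(\iota_lz)\alpha_l=0$;
\item $\iota_kK\subset K_k$, $\iota_kL\subset L_k$ and $\iota_k\iota_lH\subset H_{kl}$;
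\item the inequalities \eqref{dims} hold;
\item $\|\tr_{\hA}P_H-r\frac{q-d}q\Id\|\le r/q$;
\item the spaces $K_k$, $L_k$, $H_{kl}$ and the matrices $\alpha_l$, for $l\ne k$, are defined over $\BF_k$, while the entries of $\alpha_k$ have transcendence degree at least $\uu\vv-qN$ over $\BF_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
There are vectors $a_i(t),b_i(t),c_i(t)$ of Laurent polynomials such that $\sum_{i=1}^r a_i(t)\ot b_i(t)\ot c_i(t)$ tends to $M$ as $t\to0$, see \cite[Thm.~20.24]{BCS}. Add to them general constant vectors of $\hA,B,C$, multiplied by a high power of $t$. The limit is unchanged. At $t=1$ the $a_i$ are now independent, any $N$ of their projections to $A$ are independent, and the data are regular for some choice of the $\alpha_l$.

Let $\BF_0\subset\BC$ be a countable field containing all coefficients of these Laurent polynomials. Choose $\gamma_1,\dots,\gamma_N\in A^*$ whose $N\uu\vv$ entries are algebraically independent over $\BF_0$. Put
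\[
\xi_i(t)=\bigl(\gamma_m(a_i(t))\bigr)_{m\in[N]},\qquad \alpha_l(g)=\sum_m g_{lm}\gamma_m .
\]
The following hold at $t=1$, and hence for all but finitely many $t$: the $a_i(t)$ are independent, any $N$ of the $\xi_i(t)$ are independent, and the data are regular for $\alpha_l=\gamma_l$. For each such $t$ the data are regular for a dense set of $g$. So by Lemma \ref{ballem}, for every small $t>0$ there is a $g$ that gives regular data and satisfies \eqref{baleq}.

These pairs $(t,g)$ form a bounded semialgebraic set with a limit point on $t=0$. By the curve selection lemma \cite[Prop.~8.1.13]{BCR}, there is a real analytic arc $(t(s),g(s))$ with $t(0)=0$ that lies in this set for small $s>0$. After a reparametrization, $t(s)$ is a power of $s$. The cycle spaces along the arc are defined over the field of convergent Laurent series in $s$, so they have limits in their Grassmannians. Take these limits, and take $\alpha_l=\alpha_l(g(0))$. Then (1)--(4) follow by continuity from Lemmas \ref{rellem}, \ref{dimlem} and \ref{ballem}.

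For (5), let $\mathbb L_k\subset\BC((s))$ be the field generated over $\BF_0(s)$ by the entries of the $\alpha_l(g(s))$ with $l\ne k$. Let $\BF_k$ be its residue field, that is, the set of values at $s=0$ of its elements without a pole. Along the arc, $K_k$, $L_k$ and $H_{kl}$ are defined over $\mathbb L_k$. Dividing their Pl\"ucker vectors by a coordinate of least order shows that their limits are defined over $\BF_k$. So are the $\alpha_l$ with $l\neq k$.

Elements of $\mathbb L_k$ whose values are algebraically independent over $\BF_0$ are themselves algebraically independent over $\BF_0(s)$. Thus $\BF_k$ has transcendence degree at most $(q-1)\uu\vv$ over $\BF_0$. On the other hand, $g(0)$ has rank $q$ by \eqref{baleq}. So all the $\gamma_m$ can be recovered from $\alpha_1,\dots,\alpha_q$, the $qN$ entries of $g(0)$, and $N-q$ of the $\gamma_m$. The entries of $\alpha_1,\dots,\alpha_q$ therefore have transcendence degree at least $q\uu\vv-qN$ over $\BF_0$. Subtracting gives (5).
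\end{proof}

\section{Enlarging the cycle spaces}\label{varsect}

The space $H_{kl}$ is defined without reference to $\alpha_k$ or $\alpha_l$. We will vary $\alpha_k$ to enlarge $K$ and vary $\alpha_l$ to enlarge $L$, while the contracted products stay essentially inside $H_{kl}$.

\subsection{Three lemmas of linear algebra}
For a subspace $Y\subset\BC^m$ and a subfield $\BE\subset\BC$, let $Y^{\BE}$ be the smallest subspace that contains $Y$ and is defined over $\BE$. It shrinks as $\BE$ grows. If $\BE$ is countable, $Y^\BE$ is spanned by the images of $Y$ under $\operatorname{Aut}(\BC/\BE)$. Indeed, the reduced echelon basis of this span is fixed by the group, whose fixed field is $\BE$.

\begin{lemma}\label{declem}
Let $\mu$ be a vector-valued bilinear map on $\BC^m\times\BC^{m'}$ with coefficients in a countable field $\BE_0$. Let $Y,Z$ be subspaces with $\mu(Y,Z)=0$, and let $\nu>0$. Then there is a field $\BE$, generated over $\BE_0$ by at most $mm'/\nu$ elements, such that the span of $\mu(Y^\BE,Z^\BE)$ has dimension at most $m'\nu$.
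\end{lemma}

\begin{proof}
Start with $\BE=\BE_0$. As long as some $z\in Z$ satisfies $\dim Y^{\BE(z)}<\dim Y^\BE-\nu$, adjoin the $m'$ coordinates of $z$ to $\BE$. This happens at most $m/\nu$ times.

For the final field $\BE$ and any $z\in Z$, the kernel of $\mu(\cdot,z)$ contains $Y$ and is defined over $\BE(z)$. So it contains $Y^{\BE(z)}$, and hence $\dim\mu(Y^\BE,z)\le\nu$. The same bound holds for all images of $z$ under $\operatorname{Aut}(\BC/\BE)$. Such vectors contain a basis of $Z^\BE$.
\end{proof}

\begin{lemma}\label{genlem}
Let $Y\subset V\ot\cS$ be a subspace such that $\dim(\Id\ot\eta)Y\ge\nu>0$ for every nonzero $\eta\in\cS^*$. Let $\cN\subset\Hom(V,U)$ be a subspace of codimension $c$. Then the span $\cN Y$ has codimension at most $(\dim\cS)^2c/\nu$ in $U\ot\cS$.
\end{lemma}

\begin{proof}
Let $\Theta\subset U^*\ot\cS^*$ be the annihilator of $\cN Y$. Contraction over $\cS$ maps $\Theta\ot Y$ into $\cN^\perp\subset U^*\ot V$. Put $U_0=0$. While $\Theta\not\subset U_{i-1}\ot\cS^*$, pick $\theta_i\in\Theta$ outside this space, and let $U_i\subset U^*$ be the smallest subspace containing $U_{i-1}$ with $\theta_i\in U_i\ot\cS^*$. Each step adds at most $\dim\cS$ dimensions. If there are $e$ steps, then $\dim\Theta\le e(\dim\cS)^2$.

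The contraction of $\theta_i$ with $Y$ lies in $U_i\ot V$. Some linear form on $U^*$ that vanishes on $U_{i-1}$ sends $\theta_i$ to a nonzero $\eta\in\cS^*$. So this contraction has dimension at least $\nu$ modulo $U_{i-1}\ot V$. Hence $c\ge e\nu$.
\end{proof}

\begin{lemma}\label{avglem}
Let $Y\subset V\ot\Lambda^p$ be a subspace and $\mathcal I$ a family of $p$-subsets of $[q]$. For a uniformly random permutation $\tau$ of $[q]$, the coordinate projection of $Y$ to $V\ot\langle e_{\tau I}\mid I\in\mathcal I\rangle$ has expected dimension at least $|\mathcal I|\dim Y/\binom qp$.
\end{lemma}

\begin{proof}
Choose $\dim Y$ coordinate functions that are independent on $Y$. The projection retains each of them with probability $|\mathcal I|/\binom qp$.
\end{proof}

\subsection{The enlarged spaces}
Keep the notation of Proposition \ref{normprop}. Below, $\avg$ is the average over all triples $(j,k,l)$ with $j\in[\ww]$ and distinct $k,l\in[q]$. The product of a $V$-valued form and a $U^*$-valued form is a form with values in $V\ot U^*=A$.

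\begin{proposition}\label{bigprop}
For each triple $(j,k,l)$ there are subspaces
\[
\cF\subset\Lambda^{p-1}_{kl},\qquad X\subset V\ot\cF,\qquad \cF'\subset\Lambda^{p'-1}_{kl},\qquad X'\subset U^*\ot\cF'
\]
with the following properties. First,
\begin{equation}\label{prodeq}
\dim(H_{kl}+X\wedge X')\le\dim H_{kl}+O(n^{3/2}).
\end{equation}
Second, the densities
\[
f=\frac{\dim\cF}{\binom{q-2}{p-1}},\qquad x=\frac{\dim X}{\vv\binom{q-2}{p-1}},\qquad
f'=\frac{\dim\cF'}{\binom{q-2}{p'-1}},\qquad x'=\frac{\dim X'}{\uu\binom{q-2}{p'-1}}
\]
satisfy
\begin{equation}\label{avgeq}
\begin{aligned}
\avg\Bigl(x-\frac{\uu(p-1)}{\vv(q-p)}f\Bigr)&\ge1-\frac{r(p+1)}{q\,\vv\ww}-o(1),\\
\avg\Bigl(x'-\frac{\vv(p'-1)}{\uu(q-p')}f'\Bigr)&\ge1-\frac{r(p'+1)}{q\,\uu\ww}-o(1).
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: one column and one row.}
Let $K(j)\subset V\ot\Lambda^p$ consist of the $j$-th columns of those elements of $K$ whose later columns vanish. Let $L(j)\subset U^*\ot\Lambda^{p'}$ consist of the $j$-th rows of those elements of $L$ whose earlier rows vanish. Define $K_k(j)$ and $L_k(j)$ in the same way. They are defined over $\BF_k$. In each of the four cases, the dimensions sum over $j$ to the dimension of the original space.

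Only the $j$-th column and the $j$-th row contribute to the product of two such elements, so $K(j)\wedge L(j)\subset H$. Also $\iota_kK(j)\subset K_k(j)$, and $K(j)$ is annihilated by
\[
F=\sum_m\alpha_m\ot\iota_m:\ V\ot\Lambda^\bullet\to U\ot\Lambda^{\bullet-1}.
\]

\emph{Step 2: pruning.}
Start with $Y=K(j)$, and let $\cS\subset\Lambda^p$ be the smallest subspace with $Y\subset V\ot\cS$. If $\dim(\Id\ot\eta)Y<n^{3/4}$ for some nonzero $\eta\in\cS^*$, replace $Y$ by the kernel of $\Id\ot\eta$ on $Y$. This makes $\cS$ smaller, so it happens at most $2^q$ times. We end with $Y\subset K(j)$ of codimension $O(n^{3/4})$ that satisfies the hypothesis of Lemma \ref{genlem} with $\nu=n^{3/4}$. In the same way we obtain $Z\subset L(j)$ and $\cS'\subset\Lambda^{p'}$. These spaces depend only on $j$.

\emph{Step 3: the construction.}
The space $H_{kl}$ is defined over $\BF_k$ and over $\BF_l$, hence over their intersection. Let $\BE_0$ be generated over $\BF_k\cap\BF_l$ by the coordinates of bases of $\cS$ and $\cS'$. The bilinear map
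\[
\mu(y,z)=\iota_k\iota_l(y\wedge z)\bmod H_{kl}
\]
on $(V\ot\Lambda^p)\times(U^*\ot\Lambda^{p'})$ vanishes on $Y\times Z$. Apply Lemma \ref{declem} with $\nu=\sqrt n$. It gives a field $\BE$, generated over $\BF_k\cap\BF_l$ by $O(n^{3/2})$ elements, such that $\mu(Y^\BE,Z^\BE)$ spans a space of dimension $O(n^{3/2})$. Using the composite fields $\BE\BF_k$ and $\BE\BF_l$, put
\begin{align*}
\widetilde Y&=Y^{\BE\BF_k},& X&=\iota_l(\widetilde Y\cap\ker\iota_k),& \cF&=\iota_l\cS\cap\ker\iota_k,\\
\widetilde Z&=Z^{\BE\BF_l},& X'&=\iota_k(\widetilde Z\cap\ker\iota_l),& \cF'&=\iota_k\cS'\cap\ker\iota_l .
\end{align*}
Since $\cS$ is defined over $\BE$, we have $\widetilde Y\subset Y^\BE\subset V\ot\cS$, and so $X\subset V\ot\cF$. Likewise $\widetilde Z\subset Z^\BE$ and $X'\subset U^*\ot\cF'$. If $\iota_ky=0$ and $\iota_lz=0$, then $\iota_k\iota_l(y\wedge z)=\pm\,\iota_ly\wedge\iota_kz$. This proves \eqref{prodeq}.

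\emph{Step 4: the dimension of $X$.}
Let $\mathsf D$ be a derivation of the field $\BC$ that vanishes on $\BE\BF_k$, and apply it to vectors coordinatewise. It preserves $\widetilde Y$ and kills $\alpha_m$ for $m\ne k$. Differentiating $Fy=0$ for $y\in Y$ gives
\[
F(\mathsf Dy)=-(\mathsf D\alpha_k)(\iota_ky).
\]
The entries of $\alpha_k$ have transcendence degree at least $\uu\vv-O(n^{3/2})$ over $\BE\BF_k$, by Proposition \ref{normprop}(5). A derivation can be prescribed freely on algebraically independent elements. So the matrices $\mathsf D\alpha_k$ form a subspace $\cN\subset\Hom(V,U)$ of codimension $O(n^{3/2})$, and $F\widetilde Y\supset\iota_k(\cN Y)$. Since $F$ anticommutes with $\iota_l$, Lemma \ref{genlem} gives
\[
\dim F\iota_l\widetilde Y\ge\uu\dim\iota_k\iota_l\cS-O(n^{3/4}).
\]

Let $\pi(y)=(\iota_ky,\iota_ly)$. The map $F\iota_l$ factors through $\pi$ and vanishes on $Y$. Therefore
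\[
\dim\iota_k\widetilde Y+\dim X=\dim\pi\widetilde Y\ge\dim\pi Y+\dim F\iota_l\widetilde Y .
\]
The preimage of $K_k(j)$ under $\iota_k$ contains $Y$ and is defined over $\BF_k$, so $\iota_k\widetilde Y\subset K_k(j)$. We conclude that
\begin{equation}\label{Xeq}
\dim X\ge\dim\pi K(j)-\dim K_k(j)+\uu\dim\iota_k\iota_l\cS-O(n^{3/4}).
\end{equation}

\emph{Step 5: averaging.}
Fix $j$ and $l$, and apply Lemma \ref{avglem} to the space of scalar forms $\iota_l\cS\subset\Lambda^{p-1}_l\simeq\Lambda^{p-1}\BC^{q-1}$. The average of $\dim\iota_k\iota_l\cS$ over $k$ is at least $\frac{p-1}{q-1}\dim\iota_l\cS$. As $\dim\iota_l\cS=\dim\cF+\dim\iota_k\iota_l\cS$, it follows that
\[
\avg\dim\iota_k\iota_l\cS\ge\frac{p-1}{q-p}\avg\dim\cF .
\]
The map $\pi$ has the same kernel as the projection to the $\binom{q-1}{p-1}+\binom{q-2}{p-1}$ subsets that meet $\{k,l\}$. By Lemma \ref{avglem} and \eqref{dims},
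\begin{align*}
&\ww\cdot\avg\bigl(\dim\pi K(j)-\dim K_k(j)\bigr)\\
&\qquad\ge\Bigl[\binom{q-1}{p-1}+\binom{q-2}{p-1}\Bigr]\Bigl(\vv\ww-r\frac pq\Bigr)-\binom{q-1}{p-1}\Bigl(\vv\ww-r\frac{p-1}{q-1}\Bigr)\\
&\qquad=\binom{q-2}{p-1}\Bigl(\vv\ww-r\frac{p+1}q\Bigr).
\end{align*}
Average \eqref{Xeq}, insert these two estimates, and divide by $\vv\binom{q-2}{p-1}$. This is the first inequality in \eqref{avgeq}. The second follows from Steps 4 and 5 after transposing the matrices and exchanging $k$ with $l$.
\end{proof}

\section{Lower bounds for matrix multiplication}\label{boundsect}

\begin{theorem}\label{rectthm}
Let $u,v,w$ be positive integers and let $\beta=\sqrt{w/(u+v+w)}$. Then
\[
\ur(M_{\langle un,vn,wn\rangle})\ \ge\ \Bigl((u+v)w+\frac{\beta(1-\beta)}{1+\beta}\,uv-o(1)\Bigr)n^2 .
\]
\end{theorem}

For $u=v=w=1$ we have $\beta=1/\sqrt3$, and Theorem \ref{rectthm} becomes:

\begin{theorem}\label{mainthm}
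$\ur(\Mn)\ge\bigl(1+\frac2{\sqrt3}-o(1)\bigr)n^2$. In particular, $\ur(\Mn)>2.154\,n^2$ for all sufficiently large $n$.
\end{theorem}

\begin{remark}
A Koszul flattening with respect to $A$ certifies at most $\dim B+\dim C=(u+v)wn^2$. For $u=v$ this is the leading term of the bounds in \cite{LO,LM18}. Border rank is symmetric in $u,v,w$, so we may take $w$ to be the largest of the three. Theorem \ref{rectthm} then exceeds, for every shape, the leading coefficient available from a Koszul flattening in any of the three factors.
\end{remark}

\begin{remark}
Theorem \ref{mainthm} is asymptotic. It does not improve small cases such as $\ur(M_{\langle3\rangle})\ge17$ \cite{CHL}, and its proof uses characteristic zero. It also falls short of $3n^2-o(n^2)$, which is known for the rank \cite{Lan14}. It is incompatible with the estimate $\ur(M_{\langle2^k\rangle})\le2\cdot4^k$ for all $k\ge5$ announced in \cite{Sun}.
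\end{remark}

The last ingredient says that the spaces of Proposition \ref{bigprop} cannot both be large. It is the only place where the balancing is used.

\begin{lemma}\label{uplem}
Suppose that $\phi:=\dfrac{r(q-d)}{q\,\uu\vv}\le1$. Then for every triple $(j,k,l)$,
\[
(f-x)+(f'-x')\ \ge\ (1-\phi)\max\{0,f+f'-1\}-\frac{4r}{q\,\uu\vv}-o(1).
\]
\end{lemma}

\begin{proof}
Put $D=\binom{q-2}{d-2}$. By Schur's lemma for $\mathrm U(q-2)$, a multiple
\[
\cW:\Lambda^{p-1}_{kl}\ot\Lambda^{p'-1}_{kl}\to\Lambda^{d-2}_{kl}
\]
of the wedge product satisfies $\cW\cW^\dagger=\Id$, and both partial traces of $\cW^\dagger\cW$ are scalar. Thus $\tr\cW(S\ot\Id)\cW^\dagger=D\tr S/\binom{q-2}{p-1}$ for every operator $S$, and similarly in the second factor. Define
\[
\Pi=\cW(P_{\cF}\ot P_{\cF'})\cW^\dagger,\qquad \Xi=\cW(P_X\ot P_{X'})\cW^\dagger .
\]
Here $\Pi$ acts on $\Lambda^{d-2}_{kl}$, while $\Xi$ acts on $A\ot\Lambda^{d-2}_{kl}$ and is extended by zero to $\hA\ot\Lambda^{d-2}_{kl}$. We have $0\le\Pi\le\Id$ and $0\le\Xi\le\Id\ot\Pi$.

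For projections $P_1\le Q_1$ and $P_2\le Q_2$,
\[
P_1\ot P_2\ge Q_1\ot Q_2-(Q_1-P_1)\ot\Id-\Id\ot(Q_2-P_2).
\]
Apply this first to $\cF,\cF'$ inside the full exterior powers, and then to $X,X'$ inside $V\ot\cF$ and $U^*\ot\cF'$. We obtain
\begin{equation}\label{lowtr}
\tr\Pi\ge D\max\{0,f+f'-1\},\qquad \tr\Xi\ge\uu\vv\bigl(\tr\Pi-D(f-x)-D(f'-x')\bigr).
\end{equation}

We now bound $\tr\Xi$ from above. Let $H^+=H_{kl}+X\wedge X'$, and let $J=\iota_k\iota_l:\Lambda^d\to\Lambda^{d-2}_{kl}$. Since $JJ^\dagger=\Id$, Proposition \ref{normprop}(4) gives
\[
\Bigl\|\tr_{\hA}(JP_HJ^\dagger)-r\frac{q-d}q\Id\Bigr\|\le\frac rq .
\]
The operator $JP_HJ^\dagger$ lies between $0$ and $\Id$, and its image lies in $H^+$. Hence $E=P_{H^+}-JP_HJ^\dagger$ is positive semidefinite. By \eqref{dims} and \eqref{prodeq},
\[
\tr E\le rD\Bigl(\frac{q-d}{q-2}-\frac{q-d}q+\frac1q\Bigr)+O(n^{3/2})\le\frac{3rD}q+O(n^{3/2}).
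\]
The image of $\Xi$ also lies in $H^+$. Therefore
\begin{align*}
\tr\Xi=\tr(P_{H^+}\Xi)&\le\tr\bigl(P_{H^+}(\Id\ot\Pi)\bigr)\le\tr\bigl(JP_HJ^\dagger(\Id\ot\Pi)\bigr)+\tr E\\
&\le\phi\,\uu\vv\tr\Pi+\frac{4rD}q+O(n^{3/2}).
\end{align*}
Compare this with \eqref{lowtr} and divide by $\uu\vv D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rectthm}]
Put
\[
\vartheta=\frac{\beta v}{u+\beta v},\qquad \vartheta'=\frac{\beta u}{v+\beta u},\qquad \rho_0=\frac{w(u+\beta v)(v+\beta u)}{\beta(u+v)} .
\]
Since $w/(u+v)=\beta^2/(1-\beta^2)$, the number $\rho_0$ is the leading coefficient in the theorem. Direct substitution gives
\begin{equation}\label{params}
\frac{\rho_0\vartheta}{vw}=\frac{v+\beta u}{u+v}<1,\qquad
\frac{\rho_0\vartheta'}{uw}=\frac{u+\beta v}{u+v}<1,\qquad
\frac{\rho_0(1-\vartheta-\vartheta')}{uv}=\beta
\end{equation}
and
\begin{equation}\label{betaeq}
\frac{u\vartheta}{v(1-\vartheta)}=\frac{v\vartheta'}{u(1-\vartheta')}=\beta .
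\end{equation}

Suppose that for some $0<\rho<\rho_0$ and infinitely many $n$ we have $\ur(M)\le r:=\lfloor\rho n^2\rfloor$. Take $q$ large, and set $p=\lfloor\vartheta q\rfloor$ and $p'=\lfloor\vartheta'q\rfloor$. Then $p,p'\ge 2$ and $d<q$. By \eqref{params}, for large $n$ the inequalities \eqref{range} hold and $\phi\le\beta$. So Propositions \ref{normprop} and \ref{bigprop} and Lemma \ref{uplem} apply. Below, $\varepsilon$ stands for quantities that tend to zero when first $n\to\infty$ and then $q\to\infty$.

Consider
\[
\Delta=x+x'-\beta(f+f').
\]
The first two quantities in \eqref{params} add up to $1+\beta$. Adding the two inequalities \eqref{avgeq} and using \eqref{betaeq}, we therefore get
\[
\avg\Delta\ \ge\ 2-(1+\beta)\frac\rho{\rho_0}-\varepsilon .
\]
On the other hand $1-\phi\ge1-\beta$, so Lemma \ref{uplem} gives, for every triple,
\begin{align*}
\Delta&=(1-\beta)(f+f')-(f-x)-(f'-x')\\
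&\le(1-\beta)\bigl(f+f'-\max\{0,f+f'-1\}\bigr)+\varepsilon\ \le\ 1-\beta+\varepsilon .
\end{align*}
In the limit, these two bounds force $\rho\ge\rho_0$, a contradiction.
\end{proof}

\end{document}
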